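\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\BG}{\mathrm{BG}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\DeclareMathOperator{\area}{Area}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\preceq}{\preccurlyeq}

\title[Dehn functions of one-relator groups]{Magnus polygons, towers of
exponentials,\\ and the Dehn functions of one-relator groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

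\begin{document}

\begin{abstract}
We prove that the Dehn function of every one-relator group is bounded by a
tower of exponentials of height $O(\log n)$. The general bound available
previously was the Ackermann function. The Baumslag--Gersten group shows
that logarithmic height is best possible, so up to a polynomial change of
variable it has the largest Dehn function of any one-relator group. This
answers a question of Gersten, up to that change of variable. The same
bound holds for the distortion of Magnus subgroups and of cyclic subgroups.
The proofs rest on an inequality for polygons whose sides lie in Magnus
subgroups: the length of one side is bounded linearly in terms of any
other, with a coefficient that depends only on the remaining sides.
\end{abstract}

\maketitle

\section*{Introduction}

The Dehn function $\delta(n)$ of a finitely presented group is the greatest
number of relators needed to fill a null-homotopic word of length at most
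$n$. One would like to know which functions occur, and how the answer
depends on the form of the presentation. This article determines how fast
$\delta$ can grow when there is a single defining relation.

For arbitrary finite presentations there are few restrictions. Sapir,
Birget and Rips \cite{SBR} and Ol'shanskii \cite{Ol} realize very large
classes of functions by simulating machines. The snowflake groups of Brady
and Bridson \cite{BB} and of Brady, Bridson, Forester and Shankar
\cite{BBFS} show that much of this variety is already present in complexes
made of a few tori and annuli. For instance, they realize $n^s$ for every
rational $s>2$. Gardam and Woodhouse \cite{GW} observed that the groups of
\cite{BB} are finite-index subgroups of one-relator groups. Thus the
isoperimetric exponents of one-relator groups are dense in $[2,\infty)$,
just as for all finitely presented groups.

At the upper end of the scale much less has been known. Define
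\[ T(0)=1,\qquad T(h+1)=2^{T(h)}, \]
and put $T(h)=T(\lceil h\rceil)$ for real $h\geq0$. All logarithms are to
base $2$. Gersten \cite{Ge} proved that the Dehn function of Baumslag's
group \cite{Ba}
\[ \BG=\langle\, a,t \mid (t^{-1}at)^{-1}\,a\,(t^{-1}at)=a^2\,\rangle \]
outgrows every iterated exponential, and Platonov \cite{Pl} showed that it
is equivalent to $T(\log n)$. Gersten asked whether this is the largest
Dehn function of a one-relator group; see \cite{MUW,LN} for discussion of
the problem. Magnus's solution of the word problem \cite{Ma2} is an
induction on the relator, and the bound it gives at each stage is obtained
by iterating the bound from the stage before. The best general estimate we
know of is due to Bernasconi \cite{Be}, who showed that the Dehn function
of every one-relator group is bounded by the Ackermann function. This
leaves room for one-relator groups at every level of the primitive
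recursive hierarchy. We show that there are none beyond the level of $\BG$.

\begin{letterthm}\label{thmA}
For every finitely generated one-relator group $G$ there is a constant $C$
such that $\delta_G(n)\leq T(C\log n)$ for all $n\geq 2$.
\end{letterthm}

As usual, $f\preceq g$ means that $f(n)\leq Kg(Kn)+Kn$ for some constant
$K$. Since $C\log n=\log (n^C)$, Platonov's theorem gives the following
consequence.

\begin{lettercor}\label{corB}
For every finitely generated one-relator group $G$ there is an integer $C$
such that $\delta_G(n)\preceq\delta_{\BG}(n^C)$.
\end{lettercor}

The constant $C$ depends on $G$. The strictest reading of Gersten's
question asks whether one can take $C=1$ in Corollary~\ref{corB}, and we do
not settle that. What we determine is the order of growth of the height of
the tower: it is always $O(\log n)$, and it need not be $o(\log n)$.

Theorem~\ref{thmA} is not itself suited to an induction. We deduce it from
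two statements in which the height of the tower is governed by the number
of factors in a word, and not by their lengths. Let
$G=\langle \mathcal A\mid r\rangle$, with $\mathcal A$ finite and $r$
non-trivial and cyclically reduced. A \emph{Magnus word} is a word that
omits at least one of the generators occurring in $r$. In the next two
theorems, different words may omit different generators.

\begin{letterthm}\label{thmC}
There is a constant $C$, depending only on the presentation, with the
following property. Let $u_0,\dots,u_m$ be Magnus words, where $m\geq2$,
the word $u_0$ is reduced, and $u_0=u_1\cdots u_m$ in $G$. Let
$1\leq H\leq m$, and suppose that $\abs{u_i}\leq T(h)$ for all
$i\neq 0,H$. Then
\[ \abs{u_0}\ \leq\ T(h+C\log m)\,\bigl(\abs{u_H}+1\bigr). \]
\end{letterthm}

No assumption is made on the length of $u_H$. Thus a single long factor can
be stretched, but it cannot be exponentiated.

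\begin{letterthm}\label{thmD}
There is a constant $C$, depending only on the presentation, with the
following property. If $u_1,\dots,u_m$ are Magnus words of length at most
$T(h)$, where $m\geq 2$ and $u_1\cdots u_m=1$ in $G$, then
$\area(u_1\cdots u_m)\leq T(h+C\log m)$.
\end{letterthm}

Theorem~\ref{thmA} is the case in which each $u_i$ is one letter. At the
other extreme, if $m$ is fixed then the area is bounded by a fixed iterated
exponential of the length.

A \emph{Magnus subgroup} is a subgroup generated by a subset of
$\mathcal A$ that omits a generator occurring in $r$.

\begin{letterthm}\label{thmE}
In a finitely generated one-relator group, the distortion function of any
Magnus subgroup, and of any cyclic subgroup, is at most $T(C\log n)$ for
some $C$ and all $n\geq2$.
\end{letterthm}

Some restriction on the subgroup is needed here. The hydra groups of Dison
and Riley \cite{DR} have one-relator presentations, and they contain
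finitely generated free subgroups whose distortion reaches arbitrarily high
levels of the Ackermann hierarchy.

We use two results from the theory of one-relator groups: the
Freiheitssatz \cite{Ma1}, and Collins's theorem on intersections of Magnus
subgroups \cite{Co}. The induction is the one introduced by Magnus, in its
formulation by cyclic covers of $2$--complexes (cf.\ Howie \cite{Ho1},
Masters \cite{Mas} and Linton \cite{Li}). The shape of Theorem~\ref{thmC}
was suggested by \cite[Sections 3 and 5]{BBFS}. There the upper bound for
snowflake groups depends on an estimate for polygons in the vertex groups
which has no diagonal terms, and is therefore linear in each side.

Section~\ref{s:outline} is an informal account of the argument.
Section~\ref{s:prelim} fixes notation and draws two consequences from
Collins's theorem. In Section~\ref{s:cover} we set up the inductive step
and cut a polygon into regions by chords, and in Section~\ref{s:chords} we
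bound the lengths of these chords. Theorem~\ref{thmC} is proved in
Section~\ref{s:polygon}, and the remaining theorems in
Section~\ref{s:area}.

\section{An outline of the argument}\label{s:outline}

Magnus's method describes a one-relator group in terms of copies of a
simpler one-relator group $B$, amalgamated along Magnus subgroups. A disk
filling a word of length $n$ is cut by $O(n)$ chords into regions, and each
region is a diagram over $B$. The chords are labeled by Magnus words. One
estimates their lengths by working inwards from the boundary, applying the
distortion function of a Magnus subgroup of $B$ once for each region
crossed. This iteration is the source of the Ackermann function.

The estimate is wasteful because a region, however long its boundary, is a
polygon with few sides. We therefore make the induction about polygons with
Magnus sides. If a polygon has $m$ sides then all but $O(m)$ of its regions
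are \emph{bands}, bounded by two chords and by pieces of two sides. The
first observation is that a chord and an adjacent piece of a side together
omit a letter of the relator of $B$ (Lemma~\ref{merge}). So a band, which
appears to be a quadrilateral, is an equation between just two Magnus
words. By Collins's theorem, crossing it changes lengths by a bounded
factor.

The other $O(m)$ regions are the branch points of a tree. At each of them
we apply Theorem~\ref{thmC} for $B$, giving the role of $u_H$ to the chord
that comes from the heaviest branch. Each of the other branches carries at
most half of the weight. Hence the height of the tower rises by a bounded
amount each time the weight doubles, and this accounts for the logarithm.

To close the induction we must recover the linear dependence on
$\abs{u_H}$. The difficulty is a long run of bands between $u_H$ and $u_0$,
along which the only available bound on the chords is exponential in
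$\abs{u_H}$. We do not bound these chords at all. Instead we show that each
band contributes a controlled amount to $u_0$, however long its chords may
be (Lemma~\ref{prefix}).

\subsection*{An explicit example}
In $\BG$ put $b=t^{-1}at$, so that $b^{-N}ab^N=a^{2^N}$. The words
\[ w_0=a,\qquad w_{k+1}=(t^{-1}w_kt)^{-1}\,a\,(t^{-1}w_kt) \]
have length $6\cdot2^k-5$ and represent $a^{T(k)}$. Each exponentiation
takes place in a polygon with \emph{two} long given sides, $b^{-N}$ and
$b^N$. Each of these must be produced by its own part of the boundary, so
the length of the word doubles. Theorem~\ref{thmC} says that no one-relator
group can exponentiate using one long side alone. The example also shows
that logarithmic height is needed in both parts of Theorem~\ref{thmE}.

\section{Preliminaries}\label{s:prelim}

\subsection*{Towers and weights}
For an integer $D\geq1$ and a real number $x\geq1$ put
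\[ \Theta_D(x)=T(D\log x). \]
This function is non-decreasing. For integers $\kappa\geq1$ we have
\begin{equation}\label{theta}
\begin{gathered}
x\leq\Theta_D(x),\qquad 2^{\Theta_D(x)}\leq\Theta_D(2x),\qquad
\Theta_D(x)^{\Theta_D(x)}\leq\Theta_D(4x),\\
\Theta_{\kappa D}(x)=\Theta_D(x^\kappa).
\end{gathered}
\end{equation}
The first inequality holds because $T(h)\geq 2^h$, and the third follows
from the second because $y^y\leq 2^{2^y}$. A \emph{$D$--weight} for a path
$u$ is a real number $x\geq1$ such that $\abs u\leq\Theta_D(x)$.

\subsection*{One-relator complexes}
A \emph{one-relator complex} $X=(\Gamma,r)$ consists of a finite graph
$\Gamma$, not necessarily connected, with one $2$--cell attached along a
non-trivial cyclically reduced closed path $r$. All paths are edge paths.
We write $\abs u$ for the length of $u$ and $[u]$ for its reduced form, and
we write $u\approx v$ if $u$ and $v$ are homotopic in $X$ relative to their
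endpoints. The area of a null-homotopic closed path is the least number of
$2$--cells in a van Kampen diagram for it.

An edge is \emph{active} if $r$ traverses it. A \emph{Magnus path} is a
path that avoids some active edge. A \emph{polygon} is a null-homotopic
closed path together with a factorization into Magnus paths, called its
\emph{sides}. Sides of length zero are allowed.

The active edges form a connected graph with no vertex of valence one,
called the \emph{support} of $r$. We say that $X$ is \emph{terminal} if the
support is a circle. The \emph{complexity} of $X$ is $\abs r$ minus the
number of vertices in the support. It is a non-negative integer.

\subsection*{Magnus subgroups}
Identifying all the vertices of $X$ gives a one-relator group $G_X$,
generated by the edges of $\Gamma$, whose relator is the cyclically reduced
word $r$. Homotopic paths represent the same element of $G_X$. For an
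active edge $p$, let $M_p\leq G_X$ be the subgroup generated by all the
other edges.

\begin{theorem}[Magnus \cite{Ma1}]\label{frei}
The edges other than $p$ form a free basis of $M_p$. In particular, two
reduced homotopic paths that avoid the same active edge are equal.
\end{theorem}

\begin{theorem}[Collins \cite{Co}; see also \cite{Ho2}]\label{collins}
For active edges $p$ and $q$, the group $M_p\cap M_q$ is either the free
group on the edges other than $p$ and $q$, or the free product of that
group with an infinite cyclic group.
\end{theorem}

We only need to know that $M_p\cap M_q$ is finitely generated. Finitely
generated subgroups of free groups are undistorted, so this intersection is
quasi-isometrically embedded in both $M_p$ and $M_q$. There are finitely
many pairs $p,q$, and we obtain the first of two lemmas.

\begin{lemma}[Bigons]\label{bigon}
There is an integer $K_1=K_1(X)$ such that every element of $M_p\cap M_q$
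has length in $M_q$ at most $K_1$ times its length in $M_p$. In particular,
if $u\approx v$ are Magnus paths and $v$ is reduced, then
$\abs v\leq K_1\abs u$. \qed
\end{lemma}

The point of the second lemma is that its bound does not involve $\abs c$.

\begin{lemma}[Initial segments]\label{prefix}
There is a constant $K=K(X)$ with the following property. Let $p,q,s$ be
active edges, not necessarily distinct. Suppose that $cb\approx v$, where
$c$ is a reduced path avoiding $p$ and $s$, the path $b$ avoids $p$, and
$v$ is a reduced path avoiding $q$. Let $\nu$ be an initial segment of $v$
that avoids $s$, and suppose that $c^{-1}\nu$ is reduced. Then
$\abs\nu\leq K(\abs b+1)$.
\end{lemma}

\begin{proof}
The words $w=[cb]$ and $v$ represent the same element $g$ of
$I=M_p\cap M_q$. A geodesic from $1$ to $g$ in $I$ is a uniform
quasi-geodesic in the Cayley trees of $M_p$ and of $M_q$. It therefore lies
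within bounded Hausdorff distance of $w$ in the first tree and of $v$ in
the second. So there is an integer $k=k(X)$ such that for each initial
segment $\beta$ of $v$ we can find $z\in I$ and an initial segment $\alpha$
of $w$ with
\[ d_{M_q}(\beta,z)\leq k\qquad\text{and}\qquad d_{M_p}(\alpha,z)\leq k. \]
Lemma~\ref{bigon}, applied to $z^{-1}g$, gives
\begin{equation}\label{tails}
\abs v-\abs\beta\ \leq\ k+K_1\bigl(\abs w-\abs\alpha+k\bigr).
\end{equation}

Put $\ell=k+K_1(\abs b+k)+1$. We may assume that $\abs\nu\geq\ell$. Let
$\beta$ be the initial segment of $\nu$ of length $\abs\nu-\ell$. Then
$\abs v-\abs\beta\geq\ell$, so $\abs w-\abs\alpha>\abs b$ by
\eqref{tails}. The word $w$ is an initial segment of $c$ followed by at
most $\abs b$ letters, and hence $\alpha$ is an initial segment of $c$.

It follows that $\alpha^{-1}\beta$ is a reduced word avoiding $s$. The
element of $M_s$ that it represents has length at most $2k$ in $G_X$. There
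are only finitely many such elements, so Theorem~\ref{frei} bounds
$\abs{\alpha^{-1}\beta}$ by a constant $k'=k'(X)$. Thus
$\abs\nu\leq\ell+k'$.
\end{proof}

\subsection*{The inductive statement}
We shall prove Theorem~\ref{thmC} in a weighted form.

\begin{definition}\label{controlled}
A one-relator complex is \emph{$(D,K)$--controlled}, where $D\geq 1$ is an
integer and $K\geq1$, if the following holds. Let $u_0u_1\cdots u_m$ be a
polygon with $u_0$ reduced, let $1\leq H\leq m$, and for each $i\neq0,H$
let $x_i$ be a $D$--weight for $u_i$. Then
\begin{equation}\label{control}
\abs{u_0}\ \leq\ \Theta_D(K\Omega)\,\bigl(\abs{u_H}+1\bigr),
\qquad\text{where}\quad \Omega=1+\sum_{i\neq0,H}x_i .
\end{equation}
The complex is \emph{controlled} if this holds for some $D$ and $K$.
\end{definition}

\begin{remark}\label{multiple}
A $(D,K)$--controlled complex is $(\kappa D,K)$--controlled for every
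integer $\kappa\geq1$. Indeed, if $x_i$ is a $\kappa D$--weight then
$x_i^\kappa$ is a $D$--weight, and
$K(1+\sum x_i^\kappa)\leq(K\Omega)^\kappa$.
\end{remark}

\begin{lemma}\label{base}
A terminal complex is controlled. The fundamental group of each of its
components is a free product of a free group and a finite cyclic group.
\end{lemma}

\begin{proof}
The path $r$ is a power of an embedded circle, which gives the second
statement. Suppose that $u_0$ avoids the active edge $p$. Sending $p$ to
the complementary arc of the circle defines a retraction of $X$ onto the
graph $\Gamma-p$. Hence
\[ \abs{u_0}\leq\abs r\sum_{i\geq1}\abs{u_i}
   \leq\abs r\bigl(\abs{u_H}+\Omega\,\Theta_1(\Omega)\bigr) \]
when the $x_i$ are $1$--weights. Now \eqref{control} follows from
\eqref{theta}.
\end{proof}

\section{The complexes $X_j$ and chord diagrams}\label{s:cover}

Throughout this section and the next, $X=(\Gamma,r)$ is not terminal.

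\subsection*{The complexes $X_j$}
The support of $r$ has first Betti number at least $2$. So there is an
integer-valued $1$--cochain $\phi$ on $\Gamma$ such that $\phi(r)=0$ and
the restriction of $\phi$ to the support is not a coboundary. Let
$\widehat X$ be the associated $\Z$--cover of $X$. Its vertices are the
pairs $(v,i)$ with $v$ a vertex of $\Gamma$ and $i\in\Z$. An edge $e$ from
$v$ to $v'$ has lifts $e_i$ from $(v,i)$ to $(v',i+\phi(e))$. Fix a lift
$r_0$ of $r$, which is a closed path.

For an active edge $e$, let $J_e$ be the smallest interval of integers
containing every $i$ such that $r_0$ traverses $e_i$. For the other edges
put $J_e=\{0\}$. Let $\Gamma_0$ be the finite graph with edges $e_i$, for
$i\in J_e$, and vertices $(v,i)$, for $\abs i\leq i_0$, where $i_0$ is
large enough to include the endpoints of these edges. Let $\Gamma_j$ and
$r_j$ be the translates of $\Gamma_0$ and $r_0$ by $j\in\Z$. The
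one-relator complexes $X_j=(\Gamma_j,r_j)$ are all isomorphic, and their
union is $\widehat X$. We call $j$ the \emph{level} of $X_j$. The levels
containing a given cell form an interval of uniformly bounded length.

\begin{lemma}\label{complexity}
The complexity of $X_0$ is smaller than that of $X$.
\end{lemma}

\begin{proof}
We have $\abs{r_0}=\abs r$, and the support of $r_0$ maps onto that of $r$.
If this map were injective on vertices, then the second coordinate would
define a function on the vertices of the support of $r$ with coboundary
$\phi$.
\end{proof}

\begin{lemma}[Merging]\label{merge}
Let $p$ be an active edge of $X$ and let $E=\Gamma_j\cap\Gamma_{j'}$, where
$j'=j\pm1$. There is a lift $p^E$ of $p$ that is active in $X_j$ and does
not lie in $E$. Consequently, any concatenation of paths in $E$ and paths
in $\Gamma_j$ avoiding all lifts of $p$ is a Magnus path of $X_j$.
\end{lemma}

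\begin{proof}
Take the lowest lift of $p$ in $\Gamma_j$ if $j'=j+1$, and the highest if
$j'=j-1$. Both are traversed by $r_j$, by the definition of $J_p$.
\end{proof}

Since each cell lies in an interval of levels, $\widehat X$ is homotopy
equivalent to the graph of spaces whose vertex spaces are the components of
the $X_j$ and whose edge spaces are the components of the graphs
$\Gamma_j\cap\Gamma_{j+1}$. The edge maps are $\pi_1$--injective, by
Lemma~\ref{merge} and Theorem~\ref{frei}.

\subsection*{Chord diagrams}
For each vertex of $\widehat X$, fix one of the levels containing it. A
\emph{marking} of a path in $\widehat X$ is a factorization into
\emph{pieces}, possibly of length zero, with a level assigned to each. We
require that a piece of level $j$ lie in $\Gamma_j$, that the levels of
consecutive pieces differ by $1$, and that the first and last pieces have
the levels fixed for the initial and terminal vertices. A transition
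between consecutive pieces is a \emph{crossing}. By marking one edge at a
time we see that there is a constant $K_2$ such that every path $u$ has a
marking with at most $K_2\abs u$ crossings.

Consider a polygon in $X$ with reduced sides $u_i$, and choose for each $i$
an active edge $p_i$ that $u_i$ avoids. Lift the polygon to a
null-homotopic closed path in $\widehat X$, keeping the names of the sides.
An \emph{$i$--path} is a path in $\widehat X$ that avoids every lift of
$p_i$. Thus $u_i$ is an $i$--path. Give each side a marking with as few
crossings as possible. Draw the polygon as the boundary of a disk, with
each piece occupying a non-degenerate arc. A point at which consecutive
sides meet is a \emph{corner}.

If there are any crossings, then the normal form theorem for graphs of
groups (Britton's Lemma; see \cite{SW}) provides two consecutive ones,
from a level $j'$ to a level $j$ and back, such that the path between them
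is homotopic in $X_j$ to a reduced path $g$ in $\Gamma_j\cap\Gamma_{j'}$.
Join these crossings by a \emph{chord} with label $g$, replace the path
between them by $g$, and repeat. When no crossings remain we have a closed
path in a single $X_j$, and it is null-homotopic there because vertex
groups inject.

The result is a \emph{chord diagram}. The crossings are paired by disjoint
chords, which cut the disk into \emph{regions}. Each region has a level
$j$, and its boundary is null-homotopic in $X_j$. A chord $\gamma$ between
regions of levels $j$ and $j'$ is labeled by a reduced path in the graph
$E(\gamma)=\Gamma_j\cap\Gamma_{j'}$. By Lemma~\ref{merge}, the pieces and
labels around a region are Magnus paths of $X_j$.

\begin{lemma}\label{noloop}
No chord has both ends on the same side. Each side contributes at most one
piece to each region.
\end{lemma}

\begin{proof}
Suppose that some chord has both ends on $u_i$. An innermost such chord
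cuts off a region, of level $j$ say, bounded by one piece $a$ and by a
label $g$ in $E=\Gamma_j\cap\Gamma_{j'}$. Both paths are reduced and avoid
$p_i^E$, so $a=g$ by Theorem~\ref{frei}. Then $a$ lies in $\Gamma_{j'}$,
and the two crossings can be removed from the marking of $u_i$. This
contradicts minimality. If two pieces of $u_i$ lay on one region, then the
crossings of $u_i$ between them would be paired with each other, which we
have just excluded.
\end{proof}

\section{The lengths of chords}\label{s:chords}

A chord has \emph{type $(i,j)$} if it joins $u_i$ to $u_j$, where $i<j$.
Its \emph{inside} is the part of the disk that it cuts off containing the
corners between $u_i,u_{i+1},\dots,u_j$.

\begin{proposition}[Chord length]\label{chords}
Suppose that $X_0$ is $(D_0,K_0)$--controlled. There are a multiple $D$ of
$D_0$ and a constant $K$ with the following property. In any chord diagram,
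if $x_i,\dots,x_j$ are $D$--weights for $u_i,\dots,u_j$, then
$K(x_i+\dots+x_j)$ is a $D$--weight for the label of every chord of type
$(i,j)$.
\end{proposition}

\begin{proof}
Choose an integer $\kappa$ with $2^\kappa\geq16K_0$, and put $D=\kappa D_0$
and $\Theta=\Theta_D$. Let $K_1$ be the constant of Lemma~\ref{bigon} for
$X_0$, and put
\[ \mu_k=(\abs{u_k}+2)\,(K_1+1)^{K_2\abs{u_k}}. \]
By \eqref{theta}, after multiplying all the weights by a constant we may
assume that $x_k\geq2$ and $\mu_k\leq\Theta(x_k)$ for each $k$.

Let $\gamma$ be a chord of type $(i,j)$, with label $g$ read from $u_i$ to
$u_j$. Let $\lambda(\gamma)$ be the length of the part of $u_i$ that lies
inside $\gamma$. Write $g=nc$, where $n$ is the longest initial segment of
$g$ that is an $i$--path of length at most $\lambda(\gamma)$. Define
\[ f(\gamma)=\abs c+\abs{u_j}+1,\qquad W(\gamma)=x_{i+1}+\dots+x_j. \]
Note that $x_i$ is left out of $W(\gamma)$. We regard the corner between
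$u_{j-1}$ and $u_j$ as a degenerate chord of type $(j-1,j)$, with trivial
label and $\lambda=0$. We shall prove by induction on $j-i$ that
\begin{equation}\label{claim}
f(\gamma)\ \leq\ \Theta(W)^{W},\qquad\text{where } W=W(\gamma).
\end{equation}
This suffices, since it gives
$\abs g\leq\Theta(x_i)+\Theta(4W)\leq\Theta(8(x_i+W))$. For corners,
\eqref{claim} is clear.

Let $\gamma$ be a genuine chord, and consider the region immediately inside
it. By Lemma~\ref{noloop} this region meets sides
$u_{i_0},\dots,u_{i_s}$, where $i=i_0<\dots<i_s=j$, in pieces
$a_0,\dots,a_s$. Between $a_{t-1}$ and $a_t$ there is a chord or corner
$\gamma_t$ of type $(i_{t-1},i_t)$, with label $n_tc_t$. In the complex of
the region we have $g\approx a_0(n_1c_1)a_1\cdots(n_sc_s)a_s$. We regroup
this relation as
\begin{equation}\label{regroup}
(a_0n_1)^{-1}g\ \approx\ (c_1a_1n_2)(c_2a_2n_3)\cdots(c_sa_s).
\end{equation}
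Let $v_0$ be the reduced form of the left side, and let $v_1,\dots,v_s$ be
the bracketed factors on the right. The paths $a_t$ and $n_{t+1}$ are
$i_t$--paths, so each of $v_0,\dots,v_s$ is a Magnus path by
Lemma~\ref{merge}. Since
$\abs{a_t}+\lambda(\gamma_{t+1})\leq\abs{u_{i_t}}$ for $t<s$, we have
\[ \abs{v_t}+1\leq f(\gamma_t)\qquad(1\leq t\leq s). \]
The reduced path $g$ is an initial segment of $[a_0n_1]$ followed by a
terminal segment of $v_0$. Moreover $[a_0n_1]$ is an $i$--path of length at
most $\abs{a_0}+\lambda(\gamma_1)=\lambda(\gamma)$. Therefore
$\abs c\leq\abs{v_0}$.

Suppose that $s=1$. Then $\gamma_1$ also has type $(i,j)$, and
Lemma~\ref{bigon} gives $\abs{v_0}\leq K_1\abs{v_1}$. Hence
\begin{equation}\label{band}
f(\gamma)\leq(K_1+1)\,f(\gamma_1).
\end{equation}

Suppose that $s\geq2$. The numbers $W_t=W(\gamma_t)$ have sum $W$. If $W_h$
is the largest of them, then $W_h\leq W-2$, and $W_t\leq W/2$ for
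$t\neq h$. By the induction hypothesis and \eqref{theta},
\[ \abs{v_t}+1\leq\Theta(W_t)^{W_t}\leq\Theta_{D_0}(4W_t^\kappa), \]
so $4W_t^\kappa$ is a $D_0$--weight for $v_t$. The choice of $\kappa$ gives
\[ K_0\Bigl(1+\sum_{t\neq h}4W_t^\kappa\Bigr)
   \ \leq\ 8K_0\,(W/2)^{\kappa-1}\,W\ \leq\ W^\kappa . \]
Now apply \eqref{control} to the polygon \eqref{regroup}, with $v_h$ in the
role of $u_H$. We obtain
\[ \abs{v_0}\leq\Theta_{D_0}(W^\kappa)\,(\abs{v_h}+1)
   \leq\Theta(W)^{1+W_h}\leq\Theta(W)^{W-1}, \]
and so
\begin{equation}\label{branch}
f(\gamma)\leq(\abs{u_j}+2)\,\Theta(W)^{W-1}.
\end{equation}

Finally, start from any chord $\gamma$ of type $(i,j)$ and move inwards
across regions with $s=1$. Each step uses a different crossing of $u_j$.
After at most $K_2\abs{u_j}$ steps we therefore reach either a corner or a
chord of type $(i,j)$ to which \eqref{branch} applies. Corners satisfy
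\eqref{branch} as well. By \eqref{band},
\[ f(\gamma)\leq\mu_j\,\Theta(W)^{W-1}\leq\Theta(W)^W, \]
which proves \eqref{claim}.
\end{proof}

\section{Proof of Theorem C}\label{s:polygon}

\begin{theorem}\label{main}
Every one-relator complex is controlled.
\end{theorem}

To deduce Theorem~\ref{thmC}, apply this to the presentation complex with
all weights equal to $2^{h/D}$. Then $\Omega\leq m2^{h/D}$, and so
$\Theta_D(K\Omega)\leq T(h+D\log(Km))$.

We prove Theorem~\ref{main} by induction on complexity. By
Lemmas~\ref{base} and~\ref{complexity} we may assume that $X$ is not
terminal and that $X_0$ is controlled. Let $D$ be given by
Proposition~\ref{chords}. By Remark~\ref{multiple}, the complex $X_0$ is
$(D,K_0)$--controlled. From now on, weights are $D$--weights.

Let $u_0\cdots u_m$, $H$, $x_i$ and $\Omega$ be as in
Definition~\ref{controlled}. We may assume that all sides are reduced. Form
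a chord diagram. We call a quantity \emph{small} if it is at most
$\Theta_D(K\Omega)$ for a constant $K$ that does not depend on the polygon
or the weights. By \eqref{theta}, $\Omega$ is small, and if $y$ and $z$ are
small then so are $y+z$, $yz$ and $y^z$. Our task is to bound $\abs{u_0}$
by a small multiple of $\abs{u_H}+1$.

\subsection*{Minor paths}
Call $u_1,\dots,u_{H-1}$ the \emph{left} sides and $u_{H+1},\dots,u_m$ the
\emph{right} sides. Either family may be empty. The total length of these
sides is at most $\Omega\,\Theta_D(\Omega)$, so the number of chords with
an end on one of them is small.

A chord is \emph{minor} if it joins two left sides or two right sides. We
discard the insides of all minor chords. The \emph{minor paths} of a
remaining region are the labels of its minor chords and its pieces of left
and right sides. In a given region, each index $k$ accounts for at most one
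piece, and satisfies $i\leq k\leq j$ for at most two of the types $(i,j)$
of minor chords. By Proposition~\ref{chords}, the minor paths of the region
therefore have weights whose sum is at most a constant times $\Omega$.
Since $X_0$ is controlled, we have the following principle.
\begin{itemize}
\item[$(*)$] Suppose that the sides of a polygon in some $X_j$ are the
minor paths of one region, at most four Magnus paths of small length, and
two further Magnus paths $v$ and $v'$, with $v'$ reduced. Then
$\abs{v'}\leq S(\abs v+1)$, where $S$ is small.
\end{itemize}
The number $S$ depends on the bound for the four extra paths, but not on
the region.

\subsection*{Adjusted pieces}
Let $e\in\{0,H\}$. Read the label of a chord with an end on $u_e$ in the
direction away from $u_e$, and write it as $nc$, where now $n$ is the
longest initial segment that is an $e$--path. We call $n$ the \emph{stem}
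and $c$ the \emph{core} of the chord, relative to $u_e$. The core is either
trivial or begins with a lift of $p_e$, traversed in one direction or the
other.

Let $a$ be a piece of $u_e$, and let $nc$ and $n'c'$ be the labels of the
chords at its initial and terminal points. At a corner we use the trivial
label. The \emph{adjusted piece} is the $e$--path
\[ \nu(a)=[n^{-1}an']. \]
The stems cancel in pairs, so $u_e$ is freely equal to the product of its
adjusted pieces. In particular,
\begin{equation}\label{sum}
\abs{u_0}\ \leq\ \sum_a\abs{\nu(a)},
\end{equation}
where $a$ runs over the pieces of $u_0$. The paths $c^{-1}\nu(a)$ and
$\nu(a)c'$ are reduced, and by Lemma~\ref{merge} they are Magnus paths in
the complex of the region containing $a$.

\subsection*{The four arms}
The chords joining $u_0$ to left sides are nested around the corner between
$u_0$ and $u_1$. We call them an \emph{arm}. There are four arms, possibly
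empty: one for each choice of $u_0$ or $u_H$ and of left or right. A piece
of $u_e$ \emph{belongs to} an arm of $u_e$ if it lies between the corner
and the outermost chord of that arm.

\begin{lemma}\label{arms}
In each arm the cores have small length, and the adjusted pieces belonging
to the arm have small total length.
\end{lemma}

\begin{proof}
Orient $u_e$ away from the corner. Let $c_1,\dots,c_N$ be the cores in
order, let $c_0$ be trivial, and let $a_t$ be the piece of $u_e$ that ends
at the $t$th chord. The region containing $a_t$ gives a relation
\[ \nu(a_t)\,c_t\ \approx\ c_{t-1}\,w_t, \]
where $w_t$ is the concatenation of its minor paths. By $(*)$, with no
extra paths,
\[ \abs{\nu(a_t)}+\abs{c_t}\leq S(\abs{c_{t-1}}+1). \]
Hence $\abs{\nu(a_t)}+\abs{c_t}+1\leq(S+1)^t$. The lemma follows because
$S$ and $N$ are small.
\end{proof}

The chords not yet considered either join a left side to a right side, or
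join $u_0$ to $u_H$. Chords of these two kinds would cross, so at most one
kind occurs.

\subsection*{Case 1: no chord joins $u_0$ to $u_H$}
For $e\in\{0,H\}$, exactly one piece $a_e$ of $u_e$ belongs to neither of
its arms. Since $u_H$ is freely equal to the product of its adjusted
pieces, Lemma~\ref{arms} shows that $\abs{\nu(a_H)}$ exceeds $\abs{u_H}$ by
at most a small amount.

Let $g_1,\dots,g_N$ be the labels of the chords joining left sides to right
sides, in order from $u_H$ to $u_0$. The number $N$ is small, and may be
zero. Consider the sequence of reduced Magnus paths
\[ \nu(a_H),\ g_1,\ \dots,\ g_N,\ \nu(a_0). \]
Any two consecutive terms are, up to orientation, sides of a polygon
obtained from the boundary of one region by free reduction. The other sides
of this polygon are the minor paths of the region and at most four cores of
outermost chords of arms. These cores have small length by
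Lemma~\ref{arms}. Applying $(*)$ a total of $N+1$ times gives
\[ \abs{\nu(a_0)}+1\ \leq\ (S+1)^{N+1}\bigl(\abs{\nu(a_H)}+1\bigr). \]
The factor $(S+1)^{N+1}$ is small. Together with \eqref{sum} and
Lemma~\ref{arms}, this gives the required bound.

\subsection*{Case 2: some chord joins $u_0$ to $u_H$}
Let $\gamma_1,\dots,\gamma_N$ be these chords, from left to right, so that
$N\leq K_2\abs{u_H}$. Let $c_t$ be the core of $\gamma_t$ relative to
$u_0$. Orient both $u_0$ and $u_H$ from left to right. Let $a_0,\dots,a_N$
and $b_0,\dots,b_N$ be the pieces of $u_0$ and of $u_H$ that belong to no
arm.

We first treat the region to the left of $\gamma_1$. Let $c'$ be the core
of the outermost chord in the left arm of $u_0$. Let $n$ and $c$ be the
stem and core of the outermost chord in the left arm of $u_H$. These paths
are trivial if the arm in question is empty. The region gives a relation
\[ \nu(a_0)\,c_1\ \approx\ c'\,w\,c^{-1}\,[n^{-1}b_0], \]
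where $w$ is the concatenation of its minor paths. Let $\beta$ be the
product of the adjusted pieces belonging to the left arm of $u_H$. Then
$\beta n^{-1}b_0$ is freely equal to an initial segment of $u_H$. So
$[n^{-1}b_0]$ is an $H$--path of length at most $\abs{u_H}+\abs\beta$. The
paths $\beta$, $c$ and $c'$ have small length by Lemma~\ref{arms}. Hence
$(*)$ bounds $\abs{\nu(a_0)}$ by a small multiple of $\abs{u_H}+1$. By
symmetry the same is true of $\abs{\nu(a_N)}$.

For $0<t<N$, the region between $\gamma_t$ and $\gamma_{t+1}$ gives a
relation
\[ c_t\,b_t\ \approx\ \nu(a_t)\,c_{t+1}. \]
We apply Lemma~\ref{prefix} in the complex of this region, with
\[ p=p_H^{E(\gamma_t)},\qquad q=p_0^{E(\gamma_{t+1})},\qquad
   s=p_0^{E(\gamma_t)} \]
in the notation of Lemma~\ref{merge}. The path $c_t$ lies in
$E(\gamma_t)$, so it avoids $p$ and $s$. The $H$--path $b_t$ avoids $p$.
The $0$--path $\nu(a_t)$ avoids $q$ and $s$, and $c_{t+1}$ avoids $q$. Both
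$c_t^{-1}\nu(a_t)$ and $\nu(a_t)c_{t+1}$ are reduced. The lemma therefore
gives $\abs{\nu(a_t)}\leq K(\abs{b_t}+1)$, with $K$ depending only on
$X_0$. Summing over $t$,
\[ \sum_{0<t<N}\abs{\nu(a_t)}\ \leq\ K\bigl(\abs{u_H}+N\bigr)
   \ \leq\ K(1+K_2)\abs{u_H}. \]

Every term of \eqref{sum} has now been accounted for, and $\abs{u_0}$ is at
most a small multiple of $\abs{u_H}+1$. This completes the proof of
Theorem~\ref{main}. \qed

\section{Proofs of Theorems A, D and E}\label{s:area}

By Theorem~\ref{main}, Proposition~\ref{chords} applies to every complex
that is not terminal. Taking all weights equal to $2^{h/D}$ and using
Lemma~\ref{noloop}, we obtain the following statement.

\begin{lemma}\label{regions}
If $X$ is not terminal, there is a constant $C_1$ with the following
property. In a chord diagram for a polygon with $m\geq2$ sides of length at
most $T(h)$, every region is bounded by at most $2m$ Magnus paths, each of
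length at most $T(h+C_1\log m)$. \qed
\end{lemma}

\subsection*{Area}
Theorem~\ref{thmD} is the case of the next proposition in which $\Gamma$
has one vertex.

\begin{proposition}[Area of polygons]\label{area}
For every one-relator complex $X$ there is a constant $C$ such that every
polygon with $m\geq2$ sides of length at most $T(h)$ has area at most
$T(h+C\log m)$.
\end{proposition}

\begin{proof}
We use induction on complexity. If $X$ is terminal then it satisfies a
linear isoperimetric inequality, by Lemma~\ref{base}. The area is then at
most a constant times $mT(h)$, which suffices.

Otherwise let $C_0$ be the constant for $X_0$. Reducing the sides does not
change the area, so we may form a chord diagram. The area of the polygon is
at most the sum of the areas of the regions, and there are at most
$1+K_2mT(h)$ regions. By Lemma~\ref{regions} and the induction hypothesis,
the area is at most
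\[ \bigl(1+K_2mT(h)\bigr)\cdot T\bigl(h+C_1\log m+C_0\log(2m)\bigr). \]
This is at most $T(h+C\log m)$ for a suitable $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
We may assume that the relator is cyclically reduced. If it involves fewer
than two generators, then $G$ is virtually free and $\delta_G$ is at most
linear. Otherwise every letter is a Magnus word. A word of length at most
$n$ is then a product of $n$ Magnus words of length at most $T(0)=1$, and
Theorem~\ref{thmD} applies.
\end{proof}

\subsection*{Distortion}
For Magnus subgroups, Theorem~\ref{thmE} follows in the same way from
Theorem~\ref{thmC}, by taking $u_1,\dots,u_m$ to be single letters. Finite
cyclic subgroups are undistorted, and infinite cyclic subgroups are covered
by the next proposition, again applied to single letters.

\begin{proposition}[Powers]\label{powers}
Let $z$ be a closed path of infinite order in a one-relator complex $X$.
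There is a constant $C$ such that if $z^N\approx u_1\cdots u_m$, where
$m\geq2$ and the $u_i$ are Magnus paths of length at most $T(h)$, then
$\abs N\leq T(h+C\log m)$.
\end{proposition}

\begin{proof}
We use induction on complexity. If $X$ is terminal then $\langle z\rangle$
lies in a virtually free group. It is therefore undistorted, and $\abs N$
is at most a constant times $mT(h)$. The same bound holds if $X$ is not
terminal and $\phi(z)\neq0$.

In the remaining case $z$ lifts to a closed path $\hat z$ in $\widehat X$.
If $\hat z$ acts hyperbolically on the Bass--Serre tree of its component,
then $\abs N$ is at most the number of crossings in a marking of the lift
of $u_1\cdots u_m$. Hence $\abs N\leq K_2mT(h)$.

Otherwise $\hat z$ is homotopic to $wz_0w^{-1}$, where $z_0$ is a closed
path in some $\Gamma_j$, and $w$ and $z_0$ depend only on $z$. We may take
$j$ to be the level fixed for the base vertex of $z_0$. Form a chord
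diagram for
\[ z_0^{-N}\,w^{-1}\,u_1\cdots u_m\,w . \]
Here each edge of $w^{\pm1}$ is a separate side, and $z_0^{-N}$ is the
zeroth side, marked as a single piece of level $j$. This side need not be a
Magnus path, but it has no crossings and lies inside no chord, so the
proofs of Lemma~\ref{noloop} and Proposition~\ref{chords} are unaffected.
The region containing it expresses $z_0^N$ in $X_j$ as a product of $O(m)$
Magnus paths of length at most $T(h+O(\log m))$. The induction hypothesis,
applied to $z_0$ and $X_j$, completes the proof.
\end{proof}

\end{document}
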